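\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\im}{\mathrm i}
\newcommand{\bu}{\mathbf u}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

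\begin{document}
\title{ALMOST GLOBAL STABILITY OF GASEOUS STARS UNDER RADIAL PERTURBATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial motions of an inviscid self-gravitating gas with a physical vacuum boundary. Suppose that the pulsation frequencies of a linearly stable star satisfy a Diophantine condition. We prove that every sufficiently regular perturbation of size $\e$ stays small, free of shocks and close to a quasiperiodic pulsation for times $\e^{-r}$, with $r$ arbitrary. The condition holds for almost every small modification of the equation of state of any linearly stable star, for instance of any Lane--Emden star with $\gamma>4/3$. The result follows from an abstract theorem on degenerate quasilinear wave equations, whose proof uses a tame inequality in the time variable.
\end{abstract}

\tableofcontents

\section{Introduction}

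A ball of gas held together by its own gravity obeys the Euler--Poisson system
\begin{equation}\label{EP}
\rho_t+\operatorname{div}(\rho\mathsf u)=0,\qquad
\rho(\mathsf u_t+\mathsf u\cdot\nabla\mathsf u)+\nabla P(\rho)=-\rho\nabla\phi,\qquad
\Delta\phi=\rho .
\end{equation}
The linear stability of its radial equilibria is well understood \cite{LZ}. Variational methods give nonlinear stability in weak norms, for as long as a solution exists \cite{Re,LS}, but they say nothing about its regularity. A radial pulsation is a sound wave trapped in a cavity. It does not decay, and sound waves steepen: a plane periodic wave of amplitude $\e$ breaks after a time of order $1/\e$. It has been an open problem whether the small pulsations of an inviscid star remain regular beyond this scale. We show that for typical equations of state they do so for times $\e^{-r}$, for every $r$.

\smallskip

Consider first finitely many coupled oscillators with nonresonant frequencies. One can construct quasiperiodic solutions up to an error of any order, and every small solution follows one of them for a very long time. Bambusi \cite{Bam03} and Bambusi and Gr\'ebert \cite{BG} carried such conclusions over to semilinear PDEs. Their key idea is to truncate at a mode $N$ which is a tiny negative power of $\e$. The small divisors then cost a factor $N^C$, with $C$ independent of the regularity $s$ of the data. A tame inequality, in which only one factor of a product carries the high norm, shows that what has been neglected is of order $N^{-s}$.

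For a star this scheme meets three obstacles. The equation is quasilinear. It degenerates at the centre and at the surface. Finally, the equilibrium has only limited smoothness at the surface, so that the nonlinearity does not preserve the Sobolev spaces of high order defined by the normal modes.

We avoid the last obstacle by measuring regularity with \emph{time} derivatives. The tame inequality then becomes the following remark: a product of normal modes oscillates at most as fast as a fixed multiple of its fastest factor. This lets us approximate every regular datum, to arbitrary order, by the datum of an approximate quasiperiodic solution with $N$ frequencies. Next we straighten the acoustic metric of that solution. The linearized equation becomes a wave equation with a bounded potential, which a normal form in the Hilbert--Schmidt class controls. Energy estimates that use only time derivatives then produce the exact solution.

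\smallskip

The nonresonance condition involves the frequencies and the acoustic travel time of the star. We verify it almost surely when the sound speed is modified at random in an arbitrary range of intermediate densities. We do not decide whether it holds for the exact power laws $P=\rho^\gamma$, for which our result is conditional. Nonradial perturbations are not considered.

\smallskip

The local theory for physical vacuum is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}; for \eqref{EP} see \cite{LXZ,GL}. The results closest to ours are those of Makino \cite{Ma} and Jang \cite{Ja}. They construct solutions near a linear time-periodic pulsation, on intervals whose length grows as $\e\to0$. To our knowledge no lifespan beyond the order $1/\e$ was known for general regular perturbations of a star. Temple and Young \cite{TY} showed that a nonharmonic acoustic spectrum allows time-periodic plane sound waves without shocks.

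Almost global existence is known for some quasilinear equations on the circle \cite{De,BD}, and for semilinear equations on closed manifolds \cite{BBGI}. As in \cite{BBGI}, we control a lower norm than the one in which the data are small. The use of reversibility goes back to Moser; see \cite{BD} for its role in this context. Straightening the principal part by a quasiperiodic change of space and time is an idea of \cite{BBM}. The separation of scales in Section \ref{NRsec} follows \cite{Bo,BG}.

\section{Statement of the abstract result}

\subsection{The equation}

Put $\vt(x)=x(1-x)$. Let $\A_0$ be the space of $f\in C^\infty(0,1)$ such that $(\vt\p_x)^lf$ is bounded for every $l\ge0$. Let $\A_k$ consist of the $f$ with $f,\dots,\p_x^kf\in\A_0$. These are Fr\'echet algebras, stable under $\vt\p_x$ and under composition with smooth functions. A \emph{unit} is an element of $\A_1$ with a positive lower bound.

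Fix $a,b>0$, and let $\mu$ be $x^a(1-x)^b$ times a unit. Let $G_1(x,w,\eta)$ and $H(x,w)$ be smooth functions of $(w,\eta)$ near the origin, with values in $\A_1$. Assume $G_1(x,0,0)=1/2$ and $H=O(w^2)$, and put $G=\eta^2G_1$. The Lagrangian
\begin{equation}\label{lag}
\mu\Big(\tfrac12w_t^2-\vt G(x,w,w_x)-H(x,w)\Big)\,dx\,dt
\end{equation}
gives the equation $w_{tt}=\mu^{-1}\p_x(\mu\vt G_\eta)-\vt G_w-H_w$. We write it as
\begin{equation}\label{eq}
w_{tt}+Lw=F(w),\qquad L=-\mu^{-1}\p_x\,\mu\vt\,\p_x+V,\qquad V=H_{ww}(x,0).
\end{equation}
All $L^p$ norms refer to $\mu\,dx$. We realize $L$ as the selfadjoint operator with form domain $H^1=\{v\in L^2:\vt^{1/2}v_x\in L^2\}$, and we assume $L>0$. Define
$$
\|v\|_{D_p}=\|v\|_p+\|v_x\|_p+\|\vt v_{xx}\|_p,\qquad D=D_\infty .
$$
The map $F$ is smooth from a neighbourhood of $0$ in $D$ to $L^\infty$, and $F(0)=0$, $F'(0)=0$. Fix an integer $m_*$ with $2m_*>1+\max(a,b)$, and define $2=p_0<\dots<p_{m_*}=\infty$ by $1/p_i=1/2-i/(2m_*)$.

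\begin{lemma}\label{ell}
\begin{itemize}
\item[(i)] The spectrum of $L$ consists of simple eigenvalues $\omega_1^2<\omega_2^2<\dots$, with
\begin{equation}\label{asy}
\omega_j=j+\sigma+O(1/j),\qquad \sigma=(a+b-1)/2 .
\end{equation}
\item[(ii)] $L:D_{p_i}\to L^{p_i}$ is an isomorphism. This remains true for any bounded $V$ such that $L>0$. Moreover $\|v\|_{p_{i+1}}+\|\vt v_x\|_{p_{i+1}}\le C\|v\|_{D_{p_i}}$.
\item[(iii)] If $v\in D_2$ and $(L-\lambda)v=f\in\A_1$, then $v\in\A_2$. Each seminorm of $v$ is at most $C(1+|\lambda|)^C$ times the sum of $\|v\|_2$ and a seminorm of $f$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{app}. We denote by $e_j$ real normalized eigenfunctions.

\subsection{The theorem}

\begin{definition}\label{datum}
A pair $(w_0,w_1)$ is a \emph{datum of order $s$ and size $\e$} if there are $w_2,\dots,w_s$ such that $\|w_m\|_D\le\e$ for $0\le m\le s$, and $\sum_{m\le s}w_mt^m/m!$ solves \eqref{eq} up to $O(t^{s-1})$ in $L^\infty$.
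\end{definition}

Thus the time derivatives at $t=0$, computed from the equation, must be small in $D$. Solutions are measured by
$$
\tn{w(t)}=\|w\|_D+\|w_t\|_\infty+\|w_{tx}\|_\infty+\|w_{tt}\|_\infty .
$$
For an integer sequence $k$ put $|k|=\sum|k_j|$. We assume:

\begin{itemize}
\item[(NR)] For every $q$ there are $c_q,\tau_q>0$ such that
$$
\operatorname{dist}(k\cdot\omega,\Z)\ge c_qN^{-\tau_q}\qquad\text{for all }N\ge1,\ k\in\Z^N,\ 0<|k|\le q .
$$
\end{itemize}

\begin{theorem}\label{main}
Assume $L>0$ and \textup{(NR)}. For every integer $r\ge1$ there exist $s$, $\e_*$ and $C$ with the following property. For every datum of order $s$ and size $\e\le\e_*$, equation \eqref{eq} has a solution with $w(0)=w_0$, $w_t(0)=w_1$ and
$$
\tn{w(t)}\le C\e\qquad\text{for }|t|\le\e^{-r}.
$$
It is the only solution for which $\tn{w}$ stays small. Moreover there is a function $W$, quasiperiodic in time, such that $\tn{w(t)-W(t)}\le\e^{r+1}$ for the same times.
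\end{theorem}

The proof occupies Section \ref{proof}.

\section{Applications}

\subsection{Radial motions of a star}

We assume that
\begin{equation}\label{eos}
P(\rho)=\rho^\gamma\,\mathsf p(\rho^{\gamma-1}),\qquad\gamma>1,\quad\mathsf p\in C^\infty[0,\infty),\quad\mathsf p(0)>0,
\end{equation}
and that $c^2:=dP/d\rho>0$ for $\rho>0$. A \emph{star} is a radial equilibrium $\rho(\xi)$ of \eqref{EP}, with bounded density and finite radius $R$. Primes denote derivatives in the radius $\xi$. If $h=\int_0^\rho c^2d\rho/\rho$ is the enthalpy, then
\begin{equation}\label{hyd}
M'=\xi^2\rho,\qquad h'=c^2\rho'/\rho=-M/\xi^2,\qquad M(0)=0 .
\end{equation}
We describe radial motions with the same total mass by the position $\mathsf r=\xi(1+w(t,\xi))$ of the particle with label $\xi$. Its density is $\rho/J$, where $J=\mathsf r^2\mathsf r'/\xi^2$, and \eqref{EP} becomes
\begin{equation}\label{star}
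\mathsf r_{tt}+\frac{\mathsf r^2}{\xi^2\rho}\,\p_\xi P(\rho/J)+\frac M{\mathsf r^2}=0 .
\end{equation}
The linearized equation is $w_{tt}+\mathsf Lw=0$, with
\begin{equation}\label{Lstar}
\mathsf Lw=-\frac{(\rho c^2\xi^4w')'}{\rho\xi^4}-\frac{(3\rho c^2-4P)'}{\xi\rho}\,w .
\end{equation}
The star is \emph{linearly stable} if $\mathsf L>0$. Let $\lambda_j$ be the eigenvalues of $\mathsf L$, and put
\begin{equation}\label{freq}
\ell=\int_0^R\frac{d\xi}c,\qquad\omega_j=\frac\ell\pi\sqrt{\lambda_j},\qquad x=\sin^2\Big(\frac\pi{2\ell}\int_0^\xi\frac{d\xi}c\Big).
\end{equation}

\begin{proposition}\label{red}
In the variable $x$ and the time $\pi t/\ell$, equation \eqref{star} has the form \eqref{eq}, with $a=3/2$ and $b=n:=1/(\gamma-1)$.
\end{proposition}

\begin{proof}
We first use the variable $x_1=\xi^2/R^2$, in which the star is smooth near the centre. By \eqref{eos}, $\rho=h^nf(h)$ with $f$ smooth and positive. Near the surface $h''=-2h'/\xi-h^nf(h)$ and $h'(R)<0$. Applying $(R-\xi)\p_\xi$ repeatedly gives $h''\in\A_0$. Hence $\rho^{\gamma-1}/(1-x_1)$ is a unit and $M/\xi^3\in\A_1$.

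Let $e(\rho)=\int_0^\rho P\,d\rho/\rho^2$ and $U(\xi,J)=\rho\,e(\rho/J)$. Then $U=\rho\,(1-x_1)\Psi(x_1,J)$, where $\Psi$ is smooth in $J$ with values in $\A_1$, and $U_{JJ}(\xi,1)=\rho c^2$. The Lagrangian of \eqref{star} is $\xi^2(\rho\,\mathsf r_t^2/2-U+\rho M/\mathsf r)$. With $J_0=(1+w)^3$ we have $J-J_0=\xi J_0'/3=2(1+w)^2x_1w_{x_1}$. Therefore
\begin{align*}
\xi^2U(\xi,J)={}&\xi^2\big[U(\xi,J)-U(\xi,J_0)-U_J(\xi,J_0)(J-J_0)\big]\\
&-\tfrac13\xi^3U_\xi(\xi,J_0)+\tfrac13\big(\xi^3U(\xi,J_0)\big)' .
\end{align*}
Drop the total derivative and factor out $\rho\xi^4$. The first term gives $\vt(x_1)w_{x_1}^2$ times a smooth $\A_1$-valued function. The remaining potential terms give
$$
H=-\frac{U_\xi(\xi,J_0)}{3\xi\rho}-\frac M{\xi^3(1+w)},
$$
which is $\A_1$-valued. By \eqref{hyd}, $H_w=0$ at $w=0$, and we subtract $H|_{w=0}$. The measure $\rho\xi^4d\xi$ is $x_1^{3/2}(1-x_1)^ndx_1$ times a unit.

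Finally, $d\xi/c$ is $\vt(x_1)^{-1/2}dx_1$ times a unit. So $x/x_1$, $(1-x)/(1-x_1)$ and $dx/dx_1$ are units, and passing to $x$ preserves the structure. It also gives the normalization $G_1(x,0,0)=1/2$.
\end{proof}

\begin{theorem}\label{thmstar}
Let a star be linearly stable, and let its frequencies \eqref{freq} satisfy \textup{(NR)}. Then the conclusions of Theorem \ref{main} hold for \eqref{star}. In particular, for $|t|\le\e^{-r}$ the velocity and the enthalpy are Lipschitz up to the surface, and the enthalpy is comparable to the distance from the surface.
\end{theorem}

\begin{proof}
Apply Proposition \ref{red} and Theorem \ref{main}, with $r+1$ in place of $r$. The norm $\tn w$ bounds $J-1$, $(R-\xi)J'$ and $\mathsf r_t'$. This gives the last assertion.
\end{proof}

\begin{example}
Let $w_0,w_1$ be smooth functions of $\xi^2$ that vanish in a fixed neighbourhood of the surface. They form a datum of order $s$, of size bounded by a multiple of their $C^{s+2}$ norms in $x$. If $n$ is an integer, all coefficients are smooth up to the surface, and no condition on the support is needed.
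\end{example}

\subsection{Typical equations of state}\label{typ}

Start from any linearly stable star, with pressure law $P_*$ and mass function $M_*$. Fix a closed interval $I\subset(0,R)$ with nonempty interior, and let $C_I^\infty$ be the space of smooth functions supported in $I$. For $\eta_0$ small put
$$
\Oc=\{\psi\in C_I^\infty:\|\psi\|_{C^2}<\eta_0\}.
$$
For $\psi\in\Oc$ let $M=M_*+\psi$. The density $\rho=M'/\xi^2$ still has $\rho'<0$ on $I$, and \eqref{hyd} defines a sound speed, hence a pressure law $P$ for which $\rho$ is a star. This law satisfies \eqref{eos}, and $dP/d\rho$ differs from $dP_*/d\rho$ only for the densities taken in $I$. The new star is linearly stable if $\eta_0$ is small; see \eqref{form} below.

Choose any $\psi_1,\psi_2,\dots\in C_I^\infty$ with dense linear span, such that $\sum_i\|\psi_i\|_{C^m}<\infty$ for all $m$ and $\sum_i\|\psi_i\|_{C^2}<\eta_0$. Let the $\theta_i$ be independent and uniformly distributed in $[-1,1]$.

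\begin{theorem}\label{thmNR}
The star with $M=M_*+\sum_i\theta_i\psi_i$ satisfies \textup{(NR)} almost surely.
\end{theorem}

This is proved in Section \ref{NRsec}.

\begin{corollary}
With probability one, the conclusions of Theorem \ref{thmstar} hold for this star, for every $r$.
\end{corollary}

\begin{remark}
By \eqref{Lstar}, a star is linearly stable whenever $3\rho c^2-4P$ increases with $\rho$. So we may start from any Lane--Emden star with $\gamma>4/3$, or from any white dwarf with Chandrasekhar's pressure law. Since $\eta_0$ and the $\psi_i$ can be taken as small as we like, each of these is a limit of almost globally stable stars.
\end{remark}

\section{Proof of the abstract theorem}\label{proof}

By reversibility it suffices to treat $t\ge0$. Set
$$
k_*=4m_*+6,\qquad q=2(k_*+2)r+2,\qquad T_*=2\e^{-r},\qquad N=\lfloor\e^{-q/s}\rfloor .
$$
In an expression $N^C$, the exponent $C$ depends on $r$ and on the equation, \emph{but not on $s$}. The constants implied by $\lesssim$ may depend on $s$, but not on $\e$. Only finitely many exponents $C$ are used. We fix $s$ so large that $N^C\le\e^{-1/4}$ for all of them, and then take $\e$ small. Note that $N^{-s}\lesssim\e^q$.

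\begin{lemma}\label{div}
If $0<|k|\le q+2$ and $\sum_{j>N}|k_j|\le2$, then $|k\cdot\omega|\gtrsim N^{-C}$.
\end{lemma}

\begin{proof}
Let $\tau=\max(1,\tau_{q+2})$, $N_0=N$ and $N_{i+1}=C_1N_i^\tau$, with $C_1$ a large integer. For some $i\le2$ the interval $(N_i,N_{i+1}]$ misses the support of $k$. Write $k=k'+k''$, with $k'$ supported in $[1,N_i]$ and $k''$ beyond $N_{i+1}$.

If $k'=0$, then $|k\cdot\omega|\gtrsim1$ by Lemma \ref{ell}(i). Suppose $k'\ne0$. If $\sum k_j''=0$, then $k''\cdot\omega$ is within $O(1/N_{i+1})$ of an integer, and (NR) applies to $k'$. If $\sum k_j''\ne0$, then $|k''\cdot\omega|\ge|k'\cdot\omega|+1$.
\end{proof}

We work with smooth maps of $z\in\C^N$, $|z|\le\e^{1/2}$, with values in $\R$, in some $\A_k$, or in the Hilbert--Schmidt operators. Such a map is \emph{moderate} if each of its derivatives is $\lesssim N^C$ in each seminorm. It is \emph{flat} if, in addition, its Taylor polynomial of degree $q$ at $0$ vanishes. The words \emph{even} and \emph{odd} refer to $z\mapsto\bar z$. We expand in the monomials $z^\alpha\bar z^\beta$ and write $k=\alpha-\beta$. A real even map has real Taylor coefficients. There are at most $N^C$ monomials of degree at most $q$.

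\subsection{Approximate quasiperiodic solutions}

Given real functions $\Omega_j$ of $|z_1|^2,\dots,|z_N|^2$, put $\Phi_t(z)_j=e^{\im\Omega_jt}z_j$. Let $\p_\Omega$ be the generator of this flow. It multiplies $z^\alpha\bar z^\beta$ by $\im k\cdot\Omega$.

\begin{lemma}\label{lind}
There are moderate real polynomials $\Omega_j=\omega_j+O(|z|^2)$ in the $|z_i|^2$, and a moderate, real, even polynomial $\W(z)$ of degree $q$ with values in $\A_2$, such that the linear part of $\W$ is $\sum_{j\le N}(z_j+\bar z_j)e_j$ and
$$
\mathcal R:=\p_\Omega^2\W+L\W-F(\W)
$$
is flat with values in $\A_1$.
\end{lemma}

\begin{proof}
We determine the coefficients $\W_{\alpha\beta}$ by induction on the degree. The map $F$ sends small elements of $\A_2$ to $\A_1$. If $k$ is not plus or minus a basis vector, the equation for $\W_{\alpha\beta}$ is
$$
\big(L-(k\cdot\omega)^2\big)\W_{\alpha\beta}=f_{\alpha\beta}.
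$$
Here $f_{\alpha\beta}=f_{\beta\alpha}\in\A_1$ is real and depends on terms already constructed. By Lemma \ref{div}, the inverse operator has norm $\lesssim N^C$ in $L^2$.

If $k$ is the $j$-th basis vector, the left side contains the additional term $-2\omega_j\Omega_{j,\beta}\,e_j$, where $\Omega_{j,\beta}$ is the coefficient of $|z^\beta|^2$ in $\Omega_j$. We choose this real number so that the equation is solvable, and take $\W_{\alpha\beta}\perp e_j$. The same choice works for $-k$. Lemma \ref{ell}(iii) gives the bounds in $\A_2$.
\end{proof}

For a given $z$, the function $W(t)=\W(\Phi_tz)$ is quasiperiodic and solves \eqref{eq} with the error $\mathcal R(\Phi_tz)$.

\subsection{The tame inequality and the choice of $z$}

\begin{lemma}\label{match}
For every datum of order $s$ and size $\e$ there is $z$, with $|z|\lesssim\e$, such that $\tn{W(t)}\lesssim\e$ for all $t$, and $d_m:=w_m-\p_t^mW(0)$ satisfies $\|d_m\|_D\le\e^q$ for $m\le k_*+2$.
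\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projector onto the span of $e_1,\dots,e_N$. By the contraction principle there is $z$ with $|z|\lesssim\e$ and $\Pi d_0=\Pi d_1=0$. Put
$$
\Gamma=\max_{m\le s}N^{-m}\|d_m\|_D,\qquad S=\max_{j\le N}j^s|z_j| .
$$
A time derivative multiplies each monomial by $O(N)$. Hence, with $C$ independent of $m\le s$,
$$
\|\p_t^mW\|_D\lesssim\e N^{C+m},\qquad\|\p_t^m\mathcal R(\Phi_tz)\|_\infty\lesssim\e^{q+1}N^{C+m}.
$$
For the second bound, write $\mathcal R$ as a polynomial with terms of degree greater than $q$, plus the Taylor remainder of $F$ evaluated at $\W$, and use the chain rule. Since $F'(0)=0$, the chain rule also gives, for $m\le s-2$,
\begin{equation}\label{rec}
d_{m+2}+Ld_m=g_m,\qquad\|g_m\|_\infty\lesssim N^{C+m}\,\Xi,\qquad\Xi:=\e\Gamma+\e^{q+1}.
\end{equation}

Let $W^{\rm nl}$ be the part of $W$ of degree at least two. If $j$ is the largest index in a monomial, then $|k\cdot\Omega|\lesssim j$. We charge all the time derivatives to the factor $z_j$ or $\bar z_j$, and obtain the tame inequality
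\begin{equation}\label{tame}
\|\p_t^mW^{\rm nl}\|_D\lesssim\e N^CS,\qquad m\le s .
\end{equation}

By Lemma \ref{ell}, the norms of $\Pi L^l$ ($l\ge0$) and of $(1-\Pi)L^{-l}$ ($l\ge1$), from $L^\infty$ to $D$, are $\lesssim N^{C+2l}$ and $\lesssim N^{C-2l}$ respectively. For the second bound with $l$ large, use that $L^{-m_*-1}$ maps $L^2$ into $D$. We solve \eqref{rec} for the low modes upwards from $m=0,1$. We solve it for the high modes downwards from $m=s-1,s$. At these top levels \eqref{tame} applies, because $1-\Pi$ annihilates the linear part of $W$. The result is
\begin{equation}\label{lowhigh}
\|\Pi d_m\|_D\lesssim N^{C+m}\Xi,\qquad
\|(1-\Pi)d_m\|_D\lesssim N^{C+m}\big(N^{-s}\e(1+S)+\Xi\big).
\end{equation}

The linear part of $\p_t^mW(0)$ has the coefficient $2\operatorname{Re}((\im\Omega_j)^mz_j)$ along $e_j$. Therefore, for $m\le s-1$,
\begin{equation}\label{zj}
j^m|z_j|\lesssim\e+\sum_{i=m}^{m+1}\big(\|\Pi d_i\|_D+\|\p_t^iW^{\rm nl}(0)\|_D\big).
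\end{equation}
Take $m=s-1$ and absorb the term $\e N^CS$. This gives $S\lesssim N^C(\e+N^s\Xi)$. Inserting this in \eqref{lowhigh} we get $\Gamma\lesssim N^C(\e N^{-s}+\e\Gamma+\e^{q+1})$. Hence $\Gamma\lesssim N^C\e^{q+1}$, which proves the bound on $d_m$.

For $m$ fixed independently of $s$, we have $\|\p_t^mW^{\rm nl}\|_D\lesssim\e^2N^{C+m}$, and \eqref{zj} gives $j^m|z_j|\lesssim\e$. Since $\|e_j\|_D$ grows polynomially, a large enough $m$ yields $\tn W\lesssim\e$.
\end{proof}

\subsection{Straightening the acoustic metric}

Write $x=\sin^2(y/2)$, $y\in[0,\pi]$, so that $\p_y=\vt^{1/2}\p_x$. After an integration by parts, the Lagrangian of the equation linearized at $W$ is
\begin{equation}\label{quad}
\tfrac12\,\mathsf m(y)\big(v_t^2-c^2v_y^2-V_1v^2\big)\,dy\,dt,\qquad\mathsf m=\mu\vt^{1/2}.
\end{equation}
In this section $c^2=G_{\eta\eta}$ and $V_1=\vt G_{ww}+H_{ww}-\mu^{-1}\p_x(\mu\vt G_{\eta w})$, evaluated at $\W$. Both are even and moderate in $\A_1$.

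\begin{lemma}\label{conf}
There are moderate real polynomials $\kappa$, $\T$, $\B$ with the following properties. The first depends only on the $|z_j|^2$, the second is odd with values in $\A_2$, and the third is even with values in $\A_1$. The functions $\kappa-1$, $\T$, $\B$ vanish at $z=0$. With $\Y=\vt^{1/2}\B$, the expressions
\begin{equation}\label{CR}
\kappa+\p_\Omega\T-c(1+\Y_y),\qquad\p_\Omega\B-c\,\T_x
\end{equation}
are flat in $\A_1$.
\end{lemma}

\begin{proof}
Write the coefficients of $\T$ as $\im\T_{\alpha\beta}$, and put $\lambda=k\cdot\omega$. At each degree we must solve
$$
\kappa_{\alpha\beta}-\lambda\T_{\alpha\beta}-\p_y\Y_{\alpha\beta}=f,\qquad
\lambda\Y_{\alpha\beta}-\p_y\T_{\alpha\beta}=\vt^{1/2}g,
$$
with $\Y_{\alpha\beta}=0$ at $y=0,\pi$. Here $f,g\in\A_1$ are real and known, $f$ is symmetric in $(\alpha,\beta)$, and $g$ is antisymmetric.

If $k\ne0$ we set $\kappa_{\alpha\beta}=0$. The boundary value problem has determinant $\sin\pi\lambda$. By (NR) it has a unique solution, which is $\lesssim N^C$ and has the required symmetry. If $k=0$ then $g=0$. We take $\T_{\alpha\alpha}=0$, and let $\kappa_{\alpha\alpha}$ be the mean of $f$ in $y$.

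For the regularity, omit the indices and note that
$$
\B=\vt^{-1/2}\int_0^x\vt^{-1/2}(\kappa-\lambda\T-f),\qquad\T_x=\lambda\B-g .
$$
The same formula holds with $-\int_x^1$. Near each end the first expression is an average of the type \eqref{hardy}. The induction in the proof of Lemma \ref{ell}(iii) gives $\B\in\A_1$ and $\T\in\A_2$, with bounds $N^C$.
\end{proof}

Introduce the coordinates
\begin{equation}\label{coord}
T=\kappa t+\T(\Phi_tz,x),\qquad Y=y+\Y(\Phi_tz,x),\qquad X=\sin^2(Y/2),
\end{equation}
and put $Z(T)=\Phi_{T/\kappa}z=\Phi_{\T/\kappa}(\Phi_tz)$. The addition formula shows that $(X-x)/\vt(x)$ is moderate in $\A_1$. By Lemma \ref{comp}, moderate functions of $(\Phi_tz,x)$ are moderate functions of $(Z,X)$. Parity is preserved, and $\p_T$ acts on these functions as $\kappa^{-1}\p_\Omega$.

We call a function of $(T,X)$ and $\bu=(u,u_T,u_X)$ \emph{structured} if it has the form
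\begin{equation}\label{struct}
K=K_0(T,X,u,u_T)+\vt(X)K_1(T,X,u,u_T,u_X).
\end{equation}

\begin{proposition}\label{trans}
There are real even moderate maps $\varphi$ and $Q$, with values in $\A_1$ and $\A_0$, such that $\varphi(0)=1$, $Q(0)=0$, and the substitution $v=u/\varphi$ transforms \eqref{quad}, up to total derivatives, into
$$
\mu(X)\Big(\tfrac12u_T^2-\tfrac12\vt(X)u_X^2-\tfrac12(V+Q)u^2-K^\flat\Big)\,dX\,dT .
$$
Here $K^\flat$ is a structured quadratic form with coefficients flat in $\A_0$.
\end{proposition}

\begin{proof}
Let $\mathsf j=T_tY_y-T_yY_t$. If \eqref{CR} vanished, we would have $T_t=cY_y$ and $Y_t=cT_y$, and hence
$$
v_t^2-c^2v_y^2=c\,\mathsf j\,(v_T^2-v_Y^2).
$$
The actual error is a quadratic form in $(v_T,v_Y)$ with flat coefficients. Its mixed coefficient contains the factor $\vt^{1/2}$. Since $v_Y=\vt(X)^{1/2}v_X$, the error is structured.

Define $\varphi$ by $\varphi^2=c\,\mathsf m(y)/\mathsf m(Y)$. It is moderate in $\A_1$, because $x/X$ and $(1-x)/(1-X)$ are. Substituting $v=u/\varphi$ and integrating by parts gives the statement, with
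$$
V+Q=\frac{V_1}{c\,\mathsf j}-\frac1\varphi\big(\p_T^2-\mu^{-1}\p_X\,\mu\vt\,\p_X\big)\varphi .\qedhere
$$
\end{proof}

\subsection{Linear stability}

\begin{proposition}\label{lin}
The propagator of $u_{TT}+Lu+Q(Z(T))u=0$ in $H^1\times L^2$, between any two times in $[0,T_*]$, has norm $\lesssim N^CT_*$.
\end{proposition}

\begin{proof}
Put $\omega_{-j}=-\omega_j$ and $\zeta_j=\omega_{|j|}\langle u,e_{|j|}\rangle-\im\operatorname{sgn}(j)\langle u_T,e_{|j|}\rangle$ for $j\ne0$. The complexified equation is
\begin{equation}\label{sys}
\dot\zeta=\im\big(A+B(Z)\big)\zeta,\qquad A=\operatorname{diag}(\omega_j),\qquad
B_{jl}=\frac{\operatorname{sgn}j}{2\omega_{|l|}}\langle Qe_{|l|},e_{|j|}\rangle .
\end{equation}
Since $\sum\omega_l^{-2}<\infty$, the map $B$ is moderate in the Hilbert--Schmidt norm. It vanishes at $0$, and its Taylor coefficients are real matrices. Fix an initial time $T_0$. We construct approximate solutions of \eqref{sys} with arbitrary data.

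\emph{High modes.} Let $E_0$ be the inclusion into $\ell^2$ of the sequences supported in $|l|>N$. We look for $E=E_0+\sum E_{\alpha\beta}Z^\alpha\bar Z^\beta$ and a diagonal operator $\Delta=\sum\Delta_\alpha|Z^\alpha|^2$, with real Hilbert--Schmidt coefficients of positive degree, such that
$$
-\im\kappa^{-1}\p_\Omega E+E(A+\Delta)-(A+B)E
$$
is flat. At each degree this requires
$$
(k\cdot\omega+\omega_l-\omega_j)(E_{\alpha\beta})_{jl}+\delta_{\alpha\beta}\delta_{jl}(\Delta_\alpha)_l=f_{jl},
$$
where $f$ is a known real Hilbert--Schmidt matrix. As $|l|>N$ and $k\in\Z^N$, Lemma \ref{div} bounds the divisor from below by $N^{-C}$, unless $k=0$ and $j=l$. These exceptional entries define $\Delta_\alpha$. Dividing the others multiplies the Hilbert--Schmidt norm by at most $N^C$. The equation shows that $AE_{\alpha\beta}-E_{\alpha\beta}A$ is Hilbert--Schmidt too.

The operator $\Delta$ is real and constant along $Z(T)$. So $E(Z(T))e^{\im(A+\Delta)(T-T_0)}h$ has norm $\lesssim\|h\|$, and it solves \eqref{sys} with an error $\lesssim N^C\e^{q+1}\|h\|$.

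\emph{Low modes.} Let $t_0=T_0/\kappa$. For $h\in\C^N$ put
$$
v_h(t)=\frac d{d\theta}\Big|_{\theta=0}\W\big(\Phi_{t-t_0}(\Phi_{t_0}z+\theta h)\big),\qquad u_h=\varphi v_h .
$$
For $|t-t_0|\lesssim T_*$, the function $v_h$ and its time derivatives are $\lesssim N^CT_*|h|$ in $\A_2$. Differentiating the identity in Lemma \ref{lind}, we see that $v_h$ solves the linearized equation with an error $\lesssim N^C\e^qT_*|h|$. By Proposition \ref{trans}, $u_h$ solves \eqref{sys} with an error of the same size. On $\{T=T_0\}$ we have $|t-t_0|\lesssim\e N^C$. There $u_h$ has the coordinates $\zeta_j=2\omega_jh_j$, $\zeta_{-j}=2\omega_j\bar h_j$ for $j\le N$, up to an error $\lesssim\e N^C|h|$ in $\ell^2$. Complex linear combinations give all the low modes.

Together, the two families define operators $\mathcal J(T)$ on $\ell^2$ with
$$
\|\mathcal J(T_0)-1\|\lesssim\e N^C,\qquad\|\mathcal J\|\lesssim N^CT_*,\qquad
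\|\dot{\mathcal J}-\im(A+B)\mathcal J\|\lesssim N^C\e^qT_* .
$$
Let $\Lambda<\infty$ be the supremum of the norms of the propagator. Duhamel's formula gives $\Lambda\lesssim N^CT_*+N^C\e^qT_*^2\Lambda$. The last term can be absorbed, because $q>2r+1$.
\end{proof}

\subsection{Conclusion of the proof}

Let $\widetilde W=W+\chi_0(t)\sum_{m\le k_*+2}d_mt^m/m!$, where $\chi_0$ is smooth, equals $1$ near $0$, and vanishes for $t\ge1$. We also multiply $T-t$, $X-x$ and $\varphi-1$ by a smooth function of $t$ which is $0$ for $t\le1$ and $1$ for $t\ge2$. We keep the same names for these modified objects. Thus $\{T=0\}=\{t=0\}$, and nothing has changed for $T\ge3$.

We seek $w=\widetilde W+u/\varphi$, where $u$ has zero data. Expanding \eqref{lag} around $\widetilde W$ and using Proposition \ref{trans}, we obtain
\begin{equation}\label{equ}
u_{TT}+Lu+Qu=f+\mathcal K(u),\qquad
\mathcal K(u)=\p_TK_{u_T}+\mu^{-1}\p_X(\mu K_{u_X})-K_u ,
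\end{equation}
with the following properties.
\begin{itemize}
\item $f$ comes from the error of $\widetilde W$. For $i\le k_*$, $\|\p_T^if\|_\infty\lesssim\e^q$ and $\p_T^if|_{T=0}=0$, by Lemmas \ref{lind} and \ref{match}.
\item $K$ is structured and $O(|\bu|^2)$. Indeed $X_t=O(\vt)$, and $v_x$ enters \eqref{lag} only through $\vt G$.
\item For $|\bu|\le\e$, the derivatives in $(T,\bu)$ of $K_0$, $K_1$ and $\vt\p_XK_1$ are $\lesssim N^C$. Their Hessians at $\bu=0$, and the $T$-derivatives of these, are $\lesssim\e N^C$ for $T\le3$ and $\lesssim\e^q$ for $T\ge3$.
\end{itemize}
In particular, $\mathcal K(u)$ is a smooth function of
$$
\hat\bu=(u,\ u_T,\ u_X,\ u_{TT},\ \vt u_{TX},\ \vt u_{XX}),
$$
which vanishes at $0$ and is affine in the last three entries.

For $0<\delta\le\e^q$ we consider, with zero data, the regularized equation
\begin{equation}\label{reg}
u_{TT}+L(1+\delta\p_T)^2u+Qu=f+\mathcal K(u).
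\end{equation}
The operator acting on $u_{TT}$ is $1-K_{u_Tu_T}+\delta^2L$. By Lemma \ref{ell}(ii) it is an isomorphism from $D$ to $L^\infty$. So \eqref{reg} is an ordinary differential equation in $D\times D$. Its solution is smooth in $T$, and continues as long as $(u,u_T)$ is small in $D\times D$. Writing $u^{(j)}=\p_T^ju$, we have $u^{(j)}(0)=0$ for $j\le k_*+2$. Define
$$
\mathcal P(T)=\sup_{[0,T]}\ \max_{j\le k_*/2+2}\|u^{(j)}\|_D,\qquad
\mathcal E_j(T)=\sup_{[0,T]}\ \max_{i\le j}\big(\|u^{(i+1)}\|_2+\|u^{(i)}\|_{H^1}\big).
$$
We assume $\mathcal P\le\e^{q/2}$ up to some time $T\le T_*$, and improve this bound uniformly in $\delta$. Put
$$
\varrho(T)=N^C\big(\e\,\mathbf 1_{T\le3}+\e^{q/2}\big),\qquad\text{so that}\quad\sup\varrho+\int_0^{T_*}\varrho=o(1).
$$
Each term produced below by the chain rule has at most one factor with more than half of the time derivatives. The other factors are bounded in $L^\infty$ by $\mathcal P$.

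\smallskip
\emph{Step 1: energy estimates.} Let $1\le j\le k_*$. Apply $\p_T^j$ to \eqref{reg} and take the scalar product with $u^{(j+1)}$. The terms containing $\delta$ give the time derivative of a nonnegative quantity, plus a nonnegative quantity. On the right we have
\begin{align*}
\p_T^{j+1}K_{u_T}&=K_{u_Tu_T}u^{(j+2)}+K_{u_Tu_X}u_X^{(j+1)}+r_0,\\
\p_T^jK_{u_X}&=K_{u_Xu_X}u_X^{(j)}+K_{u_Xu_T}u^{(j+1)}+\vt r_1 .
\end{align*}
By \eqref{struct}, the $L^2$ norms of $r_0$, $\p_T^jK_u$, $\vt^{1/2}r_1$ and $\vt^{1/2}\p_Tr_1$ are $\lesssim\varrho\,\mathcal E_j$. After an integration by parts in $X$, the two terms with $K_{u_Tu_X}$ cancel. The rest of $\langle\p_T^j\mathcal K(u),u^{(j+1)}\rangle$ equals
$$
\frac d{dT}\Big(\tfrac12\langle K_{u_Tu_T}u^{(j+1)},u^{(j+1)}\rangle-\tfrac12\langle K_{u_Xu_X}u_X^{(j)},u_X^{(j)}\rangle-\langle\vt r_1,u_X^{(j)}\rangle\Big)+O(\varrho\,\mathcal E_j^2).
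$$
The bracket is also $O(\varrho\,\mathcal E_j^2)$. Finally $\|\p_T^j(Qu)\|_2\lesssim\e N^C\mathcal E_{j-1}$. Integrating in time, we find
\begin{equation}\label{en}
\|u^{(j+1)}\|_2^2+\|u^{(j)}\|_{H^1}^2\lesssim o(1)\,\mathcal E_j^2+T\big(\e^q+\e N^C\mathcal E_{j-1}\big)\mathcal E_j .
\end{equation}

For $T\le3$ we control $\mathcal E_0$ by integrating $u^{(1)}$ and $u^{(2)}$ in time. Then \eqref{en} gives $\mathcal E_{k_*}\lesssim\e^q$ on this interval. For $T\ge3$, the terms $f$, $\mathcal K(u)$ and those containing $\delta$ are $\lesssim N^C\e^q$ in $L^\infty$. Proposition \ref{lin} then gives $\mathcal E_0\lesssim N^CT_*^2\e^q$. By \eqref{en}, $\mathcal E_j\lesssim T_*(\mathcal E_{j-1}+\e^q)$. Hence
\begin{equation}\label{Ek}
\mathcal E_{k_*}\lesssim N^CT_*^{k_*+2}\e^q\lesssim N^C\e^{q/2+1}.
\end{equation}

\smallskip
\emph{Step 2: elliptic estimates.} For $0\le i\le m_*$ put
$$
\mathcal P_i=\sup_{[0,T]}\ \max_{j\le k_*-1-2i}\|u^{(j)}\|_{D_{p_i}},
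$$
and let $\mathcal P_{-1}=\mathcal E_{k_*}$. With zero data, $(1+\delta\p_T)^{-1}$ is a convolution with a positive kernel of mass one. So \eqref{reg} and Lemma \ref{ell}(ii) give, for $j\le k_*-1-2i$,
$$
\sup_{[0,T]}\|u^{(j)}\|_{D_{p_i}}\lesssim\e^q+\sup_{[0,T]}\Big(\|u^{(j+2)}\|_{p_i}+o(1)\sum_{l\le j}\|\p_T^l\hat\bu\|_{p_i}\Big).
$$
For $l\le j$, the $L^{p_i}$ norms of $u^{(l+1)}$, $u^{(l+2)}$ and $\vt u_X^{(l+1)}$ are $\lesssim\mathcal P_{i-1}$. This follows from the definition of $\mathcal E_{k_*}$ if $i=0$, and from the embedding in Lemma \ref{ell}(ii) if $i\ge1$. The other entries of $\p_T^l\hat\bu$ are bounded by $\mathcal P_i$ and can be absorbed. Thus $\mathcal P_i\lesssim\e^q+\mathcal P_{i-1}$.

Since $k_*-1-2m_*=k_*/2+2$, we have $\mathcal P=\mathcal P_{m_*}$. By \eqref{Ek}, $\mathcal P\lesssim N^C\e^{q/2+1}$, which improves the assumed bound. So the solution of \eqref{reg} exists on $[0,T_*]$, with $\mathcal P\le\e^{q/2}$.

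\smallskip
\emph{Step 3: the limit.} Along a sequence $\delta\to0$, the functions $u,u_T,u_X,u_{TT},u_{TX}$ converge locally uniformly in $[0,T_*]\times(0,1)$, and $\vt u_{XX}$ converges weakly. The limit solves \eqref{equ} and obeys the same bounds. Then $w=\widetilde W+u/\varphi$ solves \eqref{eq} for $0\le t\le\e^{-r}$, with the prescribed data. Since $X_t=O(\vt)$, the chain rule gives
$$
\tn{w-W}\lesssim N^C\e^{q/2}.
$$
The right side is $o(\e^{r+1})$. Together with Lemma \ref{match}, this proves both estimates of Theorem \ref{main}.

For uniqueness, the difference $d$ of two small solutions satisfies
$$
d_{tt}=\mu^{-1}\p_x\big(\mu\vt(a_1d_x+a_2d)\big)+\vt a_3d_x+a_4d ,
$$
with $a_1\ge1/2$ and with $a_i$, $\p_ta_1$, $\p_ta_2$ bounded. The energy estimate in $H^1\times L^2$ gives $d=0$.\qed

\section{Verification of the nonresonance property}\label{NRsec}

We use the notation of Section \ref{typ}. With $v=\xi^3w$ and $p=\rho c^2v'/\xi^2$, the equation $\mathsf Lw=\lambda w$ becomes
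\begin{equation}\label{pv}
p'=-\Big(\lambda+\frac{4M}{\xi^3}\Big)\frac{\rho v}{\xi^2},\qquad v'=-\frac{\xi^4\rho'}{M\rho^2}\,p .
\end{equation}
The corresponding quadratic form and norm are
\begin{equation}\label{form}
\int_0^R\Big(-\frac{M\rho^2}{\xi^4\rho'}\,v'^2-\frac{4M\rho}{\xi^5}\,v^2\Big)d\xi,\qquad\int_0^R\frac{\rho v^2}{\xi^2}\,d\xi .
\end{equation}
We normalize the eigenfunctions $(p_j,v_j)$ in this norm. The coefficients depend on $\psi$ only in $I$, and they are analytic functions of $\psi,\psi',\psi''$.

On finite-dimensional affine sections of $\Oc$, the $\lambda_j$ are therefore analytic \cite[Ch.~VII]{Ka}. The relative gaps between eigenvalues are of order $1/j$. So, locally, $\lambda_j$ extends to a complex neighbourhood of radius comparable to $1/j$, and the second derivatives of $\omega_j$ along a section are $O(j^4)$.

We shall use the following remark twice. \emph{If $f\not\equiv0$ is continuous on $\Oc$, and analytic on finite-dimensional sections, then $f\ne0$ almost surely.} Indeed, for $K$ large and any value of $(\theta_i)_{i>K}$, the section parametrized by $\theta_1,\dots,\theta_K\in\R$ meets the open set $\{f\ne0\}$. The section is convex, so the zeros of $f$ in it form a null set. Fubini's theorem concludes.

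\subsection{A single relation}

\begin{lemma}\label{single}
If $k\ne0$ has finite support, then $k\cdot\omega$ is not constant on $\Oc$.
\end{lemma}

\begin{proof}
Suppose that a sequence in $\Oc$ converges in $C^1$ to an element of $\Oc$. The coefficients of \eqref{pv} are affine in $\rho'$, so they converge weakly in $L^\infty(I)$. Hence the fundamental matrices converge uniformly on $I$, locally uniformly in $\lambda\in\C$. The $\lambda_j$ are the simple zeros of the Wronskian of the solutions regular at $0$ and at $R$. It follows that $\lambda_j$ converges, and that $p_j,v_j$ converge uniformly on $I$, for a suitable choice of signs.

Assume that $\sum k_j\sqrt{\lambda_j}=k_0/\ell$ on $\Oc$, for a constant $k_0$. Take $\psi=K^{-2}\chi(\xi)\cos K\xi$, with $\chi\ne0$ small, and let $K\to\infty$. The eigenvalues tend to their values at $\psi=0$. But
$$
\ell=\int_0^R\big(-\xi^2\rho'/(\rho M)\big)^{1/2}d\xi
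$$
tends to a strictly smaller value, because the square root is strictly concave. Therefore $k_0=0$.

Next consider an identity $\Psi_0+\rho'\Psi_1=0$, valid in $I$ for all $\psi\in\Oc$, where $\Psi_0,\Psi_1$ are continuous functions of $\xi,M,\rho$ and finitely many $\lambda_j,p_j,v_j$. We claim that $\Psi_1=0$. Add to $\psi$ the function $\delta^2\chi((\xi-\xi_0)/\delta)$, with $\chi$ small and $\chi''(0)\ne0$. As $\delta\to0$, this changes $\rho'(\xi_0)$ by a fixed amount, while the arguments of $\Psi_0,\Psi_1$ converge. The claim follows.

By \eqref{form}, the first variation of an eigenvalue is
$$
\dot\lambda=\int\Big(p^2\Big(\frac{\xi^4\rho'}{M\rho^2}\Big)^{\!\cdot}-\frac{4v^2}{\xi^5}(M\rho)^{\cdot}-\frac{\lambda v^2}{\xi^2}\dot\rho\Big)d\xi,\qquad\dot\rho=\dot M'/\xi^2 .
$$
Put $\Lambda=\lambda+4M/\xi^3$. Integrating by parts and using \eqref{pv}, we get $\dot\lambda=\int E\dot M\,d\xi$, where
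$$
E=-\mathcal H'-\frac{\xi^4\rho'p^2}{M^2\rho^2}-\frac{4\rho v^2}{\xi^5},\qquad
\mathcal H=\Big(\frac{\xi^4}{M^2\rho}-\frac{4\xi}{M\rho^2}\Big)p^2+\frac{2\Lambda pv}{M\rho}-\frac{\Lambda v^2}{\xi^4}.
$$
By \eqref{pv}, the coefficient of $\rho'$ in $\mathcal H'$ is
$$
\p_\rho\mathcal H-\frac{\xi^4p}{M\rho^2}\,\p_v\mathcal H=-\frac{\xi^4p^2}{M^2\rho^2}-\frac{2\lambda\xi^4p^2}{M^2\rho^3}.
$$
So the coefficient of $\rho'$ in $E$ is $2\lambda\xi^4p^2/(M^2\rho^3)$. Varying the identity $\sum k_j\sqrt{\lambda_j}=0$ gives $\sum k_j\lambda_j^{-1/2}E_j=0$ in $I$. The claim then shows that
$$
S_l:=\sum_jk_j\lambda_j^{l+1/2}p_j^2
$$
vanishes in $I$ for $l=0$ and all $\psi\in\Oc$.

Suppose that $S_l\equiv0$. Differentiating in $\xi$ gives $\sum k_j\lambda_j^{l+1/2}\Lambda_jp_jv_j=0$. Differentiate once more and take the coefficient of $\rho'$. This gives $S_{l+1}+4M\xi^{-3}S_l=0$, so $S_{l+1}\equiv0$. As the $\lambda_j$ are distinct, $k_jp_j^2=0$ in $I$ for every $j$. By \eqref{pv}, no $p_j$ vanishes on an interval. Hence $k=0$, a contradiction.
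\end{proof}

\subsection{Relations among high frequencies}

Let $Y=\int_0^\xi d\xi/c$ and $g=(\rho c\xi^4)^{1/2}$. The normalized functions $\mathsf e_j=gw_j$ solve $-\p_Y^2\mathsf e_j+\V\mathsf e_j=\lambda_j\mathsf e_j$ on $(0,\ell)$, with
$$
\V=\frac{\p_Y^2g}g-\frac{(3\rho c^2-4P)'}{\xi\rho}.
$$
We recall the classical WKB expansion; see \cite{GD} for its algebraic structure. For a smooth $\chi$ supported in a fixed compact subinterval of $(0,\ell)$, and for every $m_1$,
\begin{equation}\label{wkb}
\int\chi\,\mathsf e_j^2\,dY=\gamma_j\sum_{m<m_1}\lambda_j^{-m}\int\chi\,b_m\,dY+O(\lambda_j^{-m_1}).
\end{equation}
The number $\gamma_j$ does not depend on $\chi$. The $b_m$ are differential polynomials in $\V$, with $b_0=1$. Moreover $b_m$ is the variational derivative of a functional $I_{m+1}$, where $I_1=\int\V\,dY$ and, for $m\ge1$,
$$
I_{m+1}=\int\Big(C_m(\p_Y^{m-1}\V)^2+\text{a polynomial in lower derivatives}\Big)dY,\qquad C_m\ne0 .
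$$
Here $\gamma_j$ is comparable to $1$ for large $j$. Indeed, by the proof of Lemma \ref{ell}(i), $\mathsf e_j$ is within $O(1/j)$ in $L^2$ of an eigenfunction of the Jacobi operator in Liouville form, to which Darboux's formula applies \cite[Theorem 8.21.8]{Sz}. All this is uniform on compact subsets of a section.

Put $I_0=\ell$. We regard the $I_m$ as functionals of $M$, with the integrals taken over a fixed neighbourhood of $I$ in the variable $\xi$.

\begin{lemma}\label{rank}
For every $q$ there is $K$ such that, almost surely, $dI_0,\dots,dI_q$ are linearly independent on the span of $\psi_1,\dots,\psi_K$.
\end{lemma}

\begin{proof}
The sound speed is an analytic function of $\xi,M,M',M''$, with $\p c/\p M''\ne0$. After integrations by parts, $I_m$ is the integral of an analytic function of $\xi,M,\dots,M^{(m+2)}$, whose second derivative in the last variable does not vanish. For $m=0$ this is the concavity used above. For $m=1$ it comes from the term $(\p_Yg/g)^2$, and for $m\ge2$ from the term $(\p_Y^{m-2}\V)^2$.

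The gradient of $I_m$ is therefore a nonvanishing multiple of $M^{(2m+4)}$, plus terms of lower order. A nontrivial linear relation among the $dI_m$ on $C_I^\infty$ is then an analytic differential equation solved for the highest derivative. It forces $M$ to be analytic in the interior of $I$. Since $\Oc$ contains a $\psi$ for which this fails, some determinant $\det(dI_m(\psi_{i_l}))_{0\le m,l\le q}$ is not identically zero on $\Oc$. Apply the remark above.
\end{proof}

For $k\ne0$, let $J_k$ and $N_k$ be the smallest and the largest index in its support.

\begin{lemma}\label{high}
Fix integers $q,A\ge1$. Almost surely there is $\tau$ such that
$$
\operatorname{dist}(k\cdot\omega+l\sigma,\Z)\ge J_k^{-\tau}
$$
for all but finitely many pairs $(k,l)$ with $k\ne0$, $|k|+|l|\le q$ and $N_k\le J_k^A$.
\end{lemma}

\begin{proof}
Fix $(\theta_i)_{i>K}$. By Lemma \ref{rank} and Fubini's theorem, it suffices to work in a small closed ball of the section on which $dI_0,\dots,dI_q$ are independent. At each point of the ball choose bounded directions $\dot M_1,\dots,\dot M_q$ in the section, with $dI_0(\dot M_i)=0$ and $dI_m(\dot M_i)=\delta_{im}$ for $1\le m\le q$.

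Along a curve on which $\ell$ is constant, $\V$ changes only on a compact subinterval of $(0,\ell)$, and $\dot\lambda_j=\int\dot\V\,\mathsf e_j^2\,dY$. Write $J=J_k$ and put
$$
\mathsf s_m=\frac\ell{2\pi}\sum_jk_j\gamma_j\lambda_j^{-m-1/2},\qquad\mathsf s=\max_{0\le m<q}|\mathsf s_m| .
$$
By \eqref{wkb}, the derivative of $k\cdot\omega$ in the direction $\dot M_i$ is
\begin{equation}\label{der}
\mathsf s_{i-1}+\sum_{q\le m<m_1}O(|\mathsf s_m|)+O(J^{-2m_1}).
\end{equation}
The numbers $\lambda_j^{-1}$, for $j$ in the support of $k$, are separated by a multiple of $N_k^{-3}$. Inverting their Vandermonde matrix gives $\mathsf s\ge4J^{-\beta}$ for large $J$, with $\beta$ depending only on $q$ and $A$. These numbers are also the roots of a monic polynomial of degree at most $q$, whose other coefficients are $O(J^{-2})$. The resulting recurrence gives $\mathsf s_m=O(J^{-2}\mathsf s)$ for each $m\ge q$. Take $m_1>\beta$. Then \eqref{der} shows that the gradient of $k\cdot\omega$ is $\gtrsim J^{-\beta}$ throughout the ball, for $J$ large.

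The second derivatives of $k\cdot\omega$ are $O(J^{4A})$. Cover the ball by cubes whose side is a small multiple of $J^{-\beta-4A}$. On each cube one partial derivative is $\gtrsim J^{-\beta}$. So the set where $k\cdot\omega$ is within $J^{-\tau}$ of a given number has measure $O(J^{2\beta+4A-\tau})$. For each $J$ there are $O(J^{A(q+1)})$ relevant choices of $k$, $l$ and the integer. For $\tau$ large, the Borel--Cantelli lemma concludes.
\end{proof}

\subsection{Proof of Theorem \ref{thmNR}}

The number $\sigma=n/2+1/4$ does not depend on $\psi$. By Lemma \ref{single}, almost surely $k\cdot\omega+l\sigma\notin\Z$ for all $k\ne0$ and $l\in\Z$. Fix a star with this property, for which Lemma \ref{high} also holds for all $q$ and $A$. Given $q$, we prove that
\begin{equation}\label{ind}
\operatorname{dist}(k\cdot\omega+l\sigma,\Z)\ge c_0N_k^{-\tau}\qquad\text{for }k\ne0,\ |k|+|l|\le q,
\end{equation}
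with some $c_0>0$ and $\tau\ge1$. We use induction on the number $m$ of nonzero entries of $k$. For $m=1$ we have $N_k=J_k$, and \eqref{ind} follows from the two properties just fixed.

Assume \eqref{ind} for fewer than $m$ entries, and let $j_1<\dots<j_m$ be the support of $k$. Suppose first that $j_{i+1}\ge C_1j_i^\tau$ for some $i$, where $C_1$ is large. By \eqref{asy}, the entries beyond $j_i$ contribute an integer, plus $\sigma\sum_{j>j_i}k_j$, plus an error smaller than $c_0j_i^{-\tau}/2$. The induction hypothesis, applied to the first $i$ entries and to $l+\sum_{j>j_i}k_j$, gives \eqref{ind} with $c_0/2$.

Otherwise $N_k\lesssim J_k^{\tau^m}$. With finitely many exceptions, $N_k\le J_k^A$ for an integer $A\ge\tau^m+1$, and Lemma \ref{high} applies. For the exceptions the left side of \eqref{ind} is positive. This completes the induction, and $l=0$ gives (NR).\qed

\appendix
\section{Technical lemmas}\label{app}

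\begin{proof}[Proof of Lemma \ref{ell}]
We begin with (ii). If $v$ is in the domain of $L$, testing the form against smooth functions gives
$$
\mu\vt v_x=\int_0^x\mu g=-\int_x^1\mu g,\qquad g=Vv-Lv .
$$
Write $\mu=x^a\tilde\mu$ near $x=0$. Then
\begin{equation}\label{hardy}
v_x(x)=\frac1{(1-x)\tilde\mu(x)}\int_0^1\theta^a(\tilde\mu g)(\theta x)\,d\theta ,
\end{equation}
and there is a similar formula near $x=1$. By Minkowski's inequality, $\|v_x\|_p\le C\|g\|_p$ for $2\le p\le\infty$. The equation gives the same bound for $\vt v_{xx}$.

If $u,u_x\in L^p$, H\"older's inequality gives $|u|\le Cx^{-\nu}(\|u\|_p+\|u_x\|_p)$ near $0$, for every $\nu\ge0$ with $\nu>(a+1)/p-1$. The same holds near $1$, with $b$ in place of $a$. By the choice of $m_*$, $u\in L^{p_{i+1}}$ when $p=p_i$. Taking $u=v$ and $u=\vt v_x$ proves the embedding. Iterating from $p_0=2$ shows that $L^{-1}$ maps $L^{p_i}$ into $D_{p_i}$.

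Conversely, if $v\in D_2$, then $\mu\vt v_x$ has limits at both ends. They vanish because $v_x\in L^2$. So $v$ belongs to the domain of $L$.

For (iii), the same iteration gives $v\in D$, with a bound polynomial in $\lambda$. Now use \eqref{hardy} with $g=(V-\lambda)v-f$. The average commutes with $x\p_x$. So bounds on $(\vt\p_x)^iv$ for $i\le l$ give bounds on $(\vt\p_x)^iv_x$ for $i\le l$, hence on $(\vt\p_x)^{l+1}v$. Thus $v\in\A_1$ and $g\in\A_1$. Differentiating \eqref{hardy} gives $v_x\in\A_1$.

For (i), write $\mu=x^a(1-x)^b\mu_1$. Since $\mu_1$ is a unit, multiplication by $\mu_1^{1/2}$ conjugates $L$ to the Jacobi operator plus a bounded potential. The Jacobi eigenvalues are $(j-1)(j+a+b)$, which gives \eqref{asy}. For two eigenfunctions with the same eigenvalue, $\mu\vt$ times the Wronskian is constant and tends to zero at the ends. So the eigenvalues are simple.
\end{proof}

\begin{lemma}\label{comp}
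Let $\T_1$ and $\B_1$ be real, moderate in $\A_2$ and $\A_1$ respectively, and zero at $z=0$. Then
$$
(z,x)\mapsto(Z,X)=\big(\Phi_{\T_1(z,x)}z,\ x+\vt(x)\B_1(z,x)\big)
$$
is invertible. Composition with this map, or with its inverse, preserves moderate and flat maps with values in $\A_k$, for $k\le2$. The same holds with an additional bounded smooth parameter.
\end{lemma}

\begin{proof}
The map preserves each $|z_j|$. At fixed $x$, we have $z=\Phi_{-\theta}Z$, where $\theta=\T_1(\Phi_{-\theta}Z,x)$. This is a fixed point equation with contraction constant $\lesssim N^C\e^{1/2}$. Implicit differentiation shows that $\theta$ is moderate in $\A_2$. So we may use $Z$ in place of $z$, and it remains to treat $X=x+\vt\B_1(Z,x)$.

Both $X_x$ and $\vt(X)/\vt(x)$ are moderate in $\A_1$ and uniformly close to $1$. Hence $x\mapsto X$ is a bijection of $[0,1]$, and
$$
\p_X=X_x^{-1}\p_x,\qquad
\vt(X)\p_X=\frac{\vt(X)}{\vt(x)X_x}\,\vt(x)\p_x,\qquad
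\p_Z|_X=\p_Z|_x-\frac{\p_Z\B_1}{X_x}\,\vt(x)\p_x .
$$
All the coefficients are moderate in $\A_1$, and the claim follows by iteration. The order of vanishing at $z=0$ is preserved because $|Z|=|z|$.
\end{proof}

\end{document}
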